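\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\heff}{h_{\rm eff}}
\newcommand{\tom}{\tilde\omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{rema}[lemm]{Remark}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{thm}[lemm]{Theorem}

\numberwithin{equation}{section}

\begin{document}

\title[Localization of water waves]{Localization of water waves over a random bottom at all frequencies}
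\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider linear gravity waves in a two-dimensional channel whose bed is assembled from independent random cells, and we prove Anderson localization in the full potential theory. Almost surely the Dirichlet--Neumann operator has a complete system of exponentially decaying eigenfunctions, and away from a discrete set of frequencies waves remain exponentially confined for all time. The variations of the bottom may be large and discontinuous, and their law may be singular. The only nondegeneracy hypothesis is that two periodic arrangements of the cells have different homogenized depths. The main step is an exact reduction to the shallow water equations with a nonlocal correction. We show that the reduced system has $2\times2$ transfer matrices at every frequency, although no evanescent mode is neglected.
\end{abstract}

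\maketitle

\section{Introduction}

A surface wave that travels over an irregular seabed is partly reflected by each irregularity that it meets. It has been expected since the 1980s that in a channel these reflections eventually stop the wave, by the mechanism that Anderson found for electrons in a disordered solid. For the shallow water equations this is a statement about a random Sturm--Liouville operator, and it is well understood. These equations do not apply when the bottom is steep or when the wavelength is comparable to the depth, which is the usual situation in experiments. One must then solve the Laplace equation in the whole fluid, and the irregularities are coupled to each other by infinitely many evanescent modes.

In this paper we prove localization for this full problem, in the entire spectrum and with no small parameter. Our reduction of the problem resembles that of Craig, Lannes \& Sulem \cite{CLS}, who studied nonlinear long waves over a small periodic roughness with horizontal scale comparable to the depth. They flatten the domain and solve the resulting cell problem exactly, instead of homogenizing a shallow water expansion. The bottom is then felt at the surface through explicit smoothing Fourier multipliers, and the shallow water equations acquire a nonlocal correction. We obtain a similar structure for bottoms of any size by using conformal coordinates. The precise decay rate of the smoothing kernel turns out to separate the propagating waves from the evanescent ones at all frequencies. Homogenization enters a second time, in the proof that the disorder does scatter. We verify this in the long wave limit, and analyticity carries the conclusion to all frequencies outside a discrete set.

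The localization of water waves was proposed by Guazzelli, Guyon \& Souillard \cite{GGS} on the basis of shallow water theory. The problem in the full potential theory was posed by Devillard, Dunlop \& Souillard \cite{DDS} for a bottom made of random steps. They computed localization lengths from approximate transfer matrices, which leave out the evanescent coupling between steps, and the accompanying experiments are reported by Belzons, Guazzelli \& Parodi \cite{BGP}. The papers of Nachbin \& Papanicolaou \cite{NP} and Nachbin \cite{N95} study the transmission through a rough channel, and the localization length, by asymptotic and numerical methods. Effective long wave equations over periodic and random bottoms were derived by Rosales \& Papanicolaou \cite{RP}, Craig et al.\ \cite{CGNS} and de Bouard et al.\ \cite{dB}, and the analysis of \cite{CLS} has recently been taken up by Gloria \& Lee \cite{GL}. The use of conformal coordinates in this subject goes back at least to Kreisel \cite{Kr} and Hamilton \cite{Ha}, and formula \eqref{Mformula} below is found in Nachbin \cite{N03}.

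On the mathematical side, localization at all energies is known for random ordinary differential and difference operators. We refer to Goldsheid, Molchanov \& Pastur \cite{GMP}, and for singular laws to Carmona, Klein \& Martinelli \cite{CKM} and Damanik, Sims \& Stolz \cite{DSS}. The paper of Klein, Lacroix \& Speis \cite{KLS} treats lattice strips, which have finitely many transverse modes. All of these proofs begin with a Cauchy problem in a finite dimensional space. For a continuous waveguide the Cauchy problem is ill posed, and the results that we know of, such as that of Kleespies \& Stollmann \cite{KS}, concern the edge of the spectrum. To our knowledge, localization has not been proved before for the water wave problem in any range of frequencies.

The new parts of our argument are the construction of exact transfer matrices and the comparison of these matrices for two bottoms which agree on a half-line. The first rests on a multiplier identity, in the tradition of those of Rellich and of Vainberg and Maz'ya (see \cite{KMV}). The transfer matrices are not independent, since each depends on the whole bottom. To handle them we use the invariance principle of Ledrappier \cite{Le} together with holonomies, following Bonatti, G\'omez-Mont \& Viana \cite{BGV} and Avila, Damanik \& Zhang \cite{ADZ}, and a compactness argument of Furstenberg \& Kifer \cite{FK}. The removal of a discrete set of energies by analyticity is as in \cite{DSS}. The passage from large deviations to localization adapts the method of Jitomirskaya \& Zhu \cite{JZ}, which Ge \& Zhao \cite{GZ} extended to bounds in expectation.

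\subsection{Setting of the problem}
A \emph{cell} is a pair $(\ell,h)$, consisting of a length $\ell\in[\ell_-,\ell_+]$ and a lower semicontinuous depth profile $h:[0,1]\to[h_-,h_+]$. The four bounds are fixed positive numbers. Let $\cA$ be a set of cells which is compact for the distance $|\ell-\tilde\ell|+\sup|h-\tilde h|$, and let $\mu$ be a probability measure with support $\cA$. The set $\cA$ may be finite. We give $\cA^\Z$ the product measure $\PP$ and the shift $(\sigma\omega)_n=\omega_{n+1}$.

A sequence $\omega=(\ell_n,h_n)_{n\in\Z}$ defines a bottom by laying the cells end to end,
\[
 x_0=0,\qquad x_{n+1}=x_n+\ell_n,\qquad
 h_\omega(x)=h_n\Big(\frac{x-x_n}{\ell_n}\Big)\quad\mbox{for } x_n<x<x_{n+1},
\]
with $h_\omega(x_n)=\min(h_{n-1}(1),h_n(0))$. Vertical walls are thus allowed. The fluid at rest occupies $\Omega_\omega=\{-h_\omega(x)<y<0\}$. With gravity equal to one, the trace $\varphi$ of the velocity potential on the surface satisfies
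\begin{equation}\label{evol}
 \partial_t^2\varphi+G_\omega\varphi=0 .
\end{equation}
Here $G_\omega\varphi=\partial_y\Phi|_{y=0}$ is the Dirichlet--Neumann operator, where
\[
 \Delta\Phi=0\ \mbox{ in }\Omega_\omega,\qquad \Phi|_{y=0}=\varphi,\qquad
 \partial_n\Phi=0\ \mbox{ on the bottom}.
\]
Precisely, $G_\omega$ is the nonnegative self-adjoint operator on $L^2(\R)$ with quadratic form
\begin{equation}\label{form}
 \inf\Big\{\int_{\Omega_\omega}|\nabla\Phi|^2\ :\ \Phi\in H^1_{loc}(\Omega_\omega),\ \Phi|_{y=0}=\varphi\Big\}.
\end{equation}
Its spectral parameter $\nu$ is the square of the frequency.

When $\omega$ is periodic, the bottom has a period $\ell$, and long waves see the homogenized depth
\begin{equation}\label{heff}
 \heff(\omega)=\frac1\ell\min_\chi\int_{\Omega_\omega\cap\{0<x<\ell\}}|\nabla(x+\chi)|^2 ,
\end{equation}
the minimum being taken over $\ell$-periodic correctors $\chi\in H^1_{loc}(\Omega_\omega)$. Our standing hypothesis is that
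\begin{equation}\label{hyp}
 \mbox{there are periodic }\omega^a,\omega^b\in\cA^\Z\mbox{ with }\heff(\omega^a)\neq\heff(\omega^b).
\end{equation}
It holds for a bottom made of flat steps, as in \cite{DDS}, as soon as two different depths occur. It also holds whenever $\cA$ contains two cells of equal length of which one is deeper than the other (Proposition \ref{cell}), for instance when a bar of any shape is present or absent at random. Some hypothesis is necessary, since flat cells of equal depth and random length produce a flat bottom.

\subsection{Description of results}
The first result is deterministic. In a suitable horizontal coordinate $\xi$, the equation $G_\omega\varphi=\nu\varphi$ becomes a system for the potential $\varphi$ and the horizontal flux $\psi$,
\begin{equation}\label{sys}
 \left\lbrace
 \begin{array}{l}
 \varphi'=\psi+\nu\,\cK(M\varphi),\\
 \psi'=-\nu M\varphi,
 \end{array}\right.
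 \qquad \cK=i\Big(\coth D-\frac1D\Big),\quad D=-i\partial_\xi ,
\end{equation}
in which $M(\xi)$ is a smoothed depth. Without the term in $\cK$ this is a linear shallow water system. We show in Theorem \ref{transfer} that for every $\nu\geq0$ the nonlocal system \eqref{sys} has exactly one solution in $L^2(e^{-\pi|\xi|}d\xi)$ with given values $(\varphi(0),\psi(0))$. This defines $2\times2$ transfer matrices and a Lyapunov exponent $\gamma(\nu)$ per cell. Under hypothesis \eqref{hyp}, $\gamma$ is positive outside a deterministic set $\cE\subset[0,\infty)$ which has no finite point of accumulation.

The second and main result, Theorem \ref{main}, is localization. Almost surely $L^2(\R)$ has an orthonormal basis of eigenfunctions of $G_\omega$, every eigenvalue is simple, and every eigenfunction satisfies
\[
 \lim_{|x|\to\infty}\frac1{|x|}\log\big(|\varphi(x)|+|\psi(x)|\big)=-\frac{\gamma(\nu)}{\EE\,\ell_0}<0 .
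\]
Moreover, if $\chi_m$ is the indicator function of $[x_m,x_{m+1}]$ and $I$ is a compact interval in $[0,\infty)\setminus\cE$, the propagator of \eqref{evol} obeys
\[
 \EE\,\sup_{t\in\R}\big\|\chi_m\,e^{it\sqrt{G_\omega}}\,1_I(G_\omega)\,\chi_{m'}\big\|\leq Ce^{-c|m-m'|}.
\]
The exceptional set restricts this last estimate only. The statement about eigenfunctions covers the whole spectrum.

\section{The equations in a flat strip}

\subsection{Notation}
We write $\|\cdot\|$ for the Hilbert--Schmidt norm of a $2\times2$ matrix, so that $\|P^{-1}\|=\|P\|/|\det P|$. Constants $C$ may depend on $h_\pm$, $\ell_\pm$ and on an upper bound $\Lambda$ for $\nu$. Further dependences will be clear from the statements. For $\alpha>0$ let
\[
 X_\alpha=\{u\ :\ |u|_\alpha:=|e^{-\alpha|\xi|}u|_{L^2(\R)}<\infty\},\qquad X=X_{\pi/2},
\]
and write $|u|_X=|u|_{\pi/2}$. These spaces are invariant under translations. We set $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and $\cI u(\xi)=\int_0^\xi u$. The multipliers $\cK$ and $i\tanh D$ are principal value convolutions with the real odd kernels
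\begin{equation}\label{kernels}
 -\frac{\sgn s}{e^{\pi|s|}-1}\qquad\mbox{and}\qquad-\frac1{2\sinh(\pi s/2)} .
\end{equation}

\begin{lemm}\label{weights}
{\bf (i)} Let $\log\rho$ be Lipschitz with constant $\alpha$. Then $\cK$ is bounded on $L^2(\rho^2d\xi)$ if $\alpha<\pi$, and $\tanh D$ is bounded on it if $\alpha<\pi/2$.

{\bf (ii)} The operators $e^{-\alpha|\xi|}\cK e^{\alpha|\xi|}$ and $e^{-\alpha|\xi|}\cI e^{\alpha|\xi|}$ are bounded on $L^2$ and depend continuously in norm on $\alpha\in(0,\pi)$.
\end{lemm}

\begin{proof}
Both multipliers are bounded on $L^2$. The kernel of $\rho\cK\rho^{-1}-\cK$ at $(\xi,\xi-s)$ is bounded by $(e^{\alpha|s|}-1)/(e^{\pi|s|}-1)$, which is integrable in $s$, and Young's inequality applies. The case of $\tanh D$ is the same. The kernel of $e^{-\alpha|\xi|}\cI e^{\alpha|\xi|}$ is bounded by $e^{-\alpha|s|}$. Finally, the $\alpha$-derivatives of the two kernels in (ii) are bounded by the integrable functions $|s|e^{\alpha|s|}/(e^{\pi|s|}-1)$ and $|s|e^{-\alpha|s|}$.
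\end{proof}

\subsection{Conformal change of variables}
The doubled domain $U_\omega=\{x+iy:|y|<h_\omega(x)\}$ is open and simply connected. Let $F=F_\omega$ be the conformal map of the strip $\{w=\xi+i\eta:|\eta|<1\}$ onto $U_\omega$ with $F(0)=0$ and $F'(0)>0$. By uniqueness $F$ commutes with complex conjugation. It therefore maps $\R$ increasingly onto $\R$, and the strip $S=\{-1<\eta<0\}$ onto $\Omega_\omega$. We put
\[
 M_\omega=F_\omega'|_\R,\qquad \xi_n=F_\omega^{-1}(x_n).
\]
Uniqueness also gives $F_{\sigma^n\omega}=F_\omega(\cdot+\xi_n)-x_n$, and hence
\begin{equation}\label{cov}
 M_{\sigma^n\omega}=M_\omega(\cdot+\xi_n).
\end{equation}

\begin{prop}\label{conf}
One has
\begin{equation}\label{ahl}
 |\Re F(w)-F(\Re w)|\leq10h_+ ,
\end{equation}
and $M=M_\omega$ satisfies
\begin{equation}\label{adm}
 h_-\leq M\leq h_+,\qquad |M'|\leq\pi M-\frac\pi2h_- .
\end{equation}
The map $\omega\mapsto M_\omega$ is continuous for locally uniform convergence.
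\end{prop}

\begin{proof}
We use the distortion theorem of Ahlfors \cite[Chapter IV]{Ne}. If $J=\int_x^{x'}ds/(2h_\omega(s))>2$, it says that the infimum of $\Re F^{-1}$ on the vertical section of $U_\omega$ at $x'$ exceeds its supremum on the section at $x$ by at least $2J-8$. This is positive when $x'-x=10h_+$. Therefore
\[
 F^{-1}(x-10h_+)<\Re F^{-1}(x+iy)<F^{-1}(x+10h_+),
\]
which is \eqref{ahl}.

In particular $F$ is bounded on bounded sets, and it has boundary values in $\partial U_\omega$ almost everywhere. Thus $-\Im F$ is a bounded harmonic function in $S$, equal to $0$ on $\eta=0$ and to a function $d(\xi)\in[h_-,h_+]$ on $\eta=-1$. It is the convolution of $d$ with the Poisson kernel $\frac12\sin(\pi|\eta|)/(\cosh\pi\xi+\cos\pi\eta)$. Since $M=\partial_\eta\Im F$ on $\eta=0$,
\begin{equation}\label{Mformula}
 M=\frac D{\sinh D}\,d=k*d,\qquad k(s)=\frac\pi4\sech^2\frac{\pi s}2 .
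\end{equation}
We have $\int k=1$, $|k'|\leq\pi k$ and $\int|k'|=\pi/2$. Hence $h_-\leq M\leq h_+$ and $\pi M-|M'|\geq(\pi k-|k'|)*d\geq\pi h_-/2$.

If $\omega^j\to\omega$, every compact subset of $U_\omega$ eventually lies in $U_{\omega^j}$, and every point outside $U_\omega$ is a limit of points outside $U_{\omega^j}$. The kernel theorem of Carath\'eodory \cite[Theorem 1.8]{Po} then gives $F_{\omega^j}\to F_\omega$ locally uniformly.
\end{proof}

A smooth function $M$ satisfying \eqref{adm} will be called \emph{admissible}. The Dirichlet integral in \eqref{form} is conformally invariant. Consequently $\varphi\mapsto\varphi\circ F$ is a unitary map of $L^2(dx)$ onto $L^2(Md\xi)$ which carries $G_\omega$ to $M^{-1}D\tanh D$, with domain $H^1(\R)$. We make this identification from now on, so that the eigenvalue equation reads
\begin{equation}\label{eig}
 D\tanh D\,\varphi=\nu M\varphi .
\end{equation}

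The next proposition measures how fast $M$ forgets a distant part of the bottom. The value $\pi$ of the exponent will be essential.

\begin{prop}\label{memory}
Suppose that $\omega_n=\tom_n$ for $n\geq0$. There is a real number $s$ with $|s|\leq C$ such that
\[
 |M_\omega(\xi)-M_{\tom}(\xi+s)|\leq C\min(1,e^{-\pi\xi}),\qquad
 |\tilde\xi_n-s-\xi_n|\leq Ce^{-\pi\xi_n}\quad(n\geq0).
\]
\end{prop}

\begin{proof}
The two domains coincide in $\{x>0\}$. Let $R=(10h_++1)/h_-$. By \eqref{ahl}, $F_\omega$ maps the half-strip $\xi>R$ into $\{x>1\}$. So $\Theta=F_{\tom}^{-1}\circ F_\omega$ is holomorphic there, and by \eqref{ahl} again it maps bounded sets to bounded sets. When $w$ tends to a point of $\eta=1$, $F_\omega(w)$ approaches the common boundary, and thus $\Im\Theta(w)\to1$.

It follows that $\Im\Theta-\eta$ is harmonic and bounded by $1$ in $\{\xi>R,\ 0<\eta<1\}$, and vanishes on the horizontal sides. It is then equal to $\sum_{j\geq1}c_je^{-j\pi(\xi-R)}\sin j\pi\eta$ with $|c_j|\leq2$. For real $\xi\geq R+1$ this gives
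\[
 \Theta(\xi)=\xi+s+O(e^{-\pi\xi}),\qquad\Theta'(\xi)=1+O(e^{-\pi\xi}).
\]
On the whole real axis $\Theta$ is defined and $|\Theta(\xi)|\leq|\xi|h_+/h_-$, so $|s|\leq C$. We conclude by using $\tilde\xi_n=\Theta(\xi_n)$, $M_\omega=(M_{\tom}\circ\Theta)\Theta'$ and \eqref{adm}.
\end{proof}

\subsection{The cell problem}

\begin{prop}\label{cell}
If $\omega$ has period $n$, and $\ell=x_n$, $L=\xi_n$, then
\[
 \heff(\omega)=\frac\ell L=\frac1L\int_0^LM_\omega\,d\xi .
\]
Hypothesis \eqref{hyp} holds if $\cA$ contains cells $(\ell,h)$ and $(\ell,\tilde h)$ with $h\leq\tilde h$, the inequality being strict on a set of positive measure.
\end{prop}

\begin{proof}
We have $F(w+L)=F(w)+\ell$. In the variables $(\xi,\eta)$, problem \eqref{heff} is to minimize the Dirichlet integral per period among functions on $S$ which increase by $\ell$ under translation by $L$. The minimizer is $\ell\xi/L$ and the minimum is $\ell^2/L$. The gradient of the minimizer vanishes nowhere. So the minimizer for the constant sequence $(\ell,\tilde h)$ restricts to a competitor of strictly smaller energy for the constant sequence $(\ell,h)$.
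\end{proof}

\begin{rema}
Up to a factor, $\xi$ is the corrected coordinate $x+\chi$. For a depth $1-\beta b$ with $\beta$ small, \eqref{Mformula} gives $d\xi/dx=1+\beta(D/\sinh D)b$ to first order. This is the velocity profile of the locally stationary corrector of \cite{CLS} in the limit of a slow current.
\end{rema}

\section{Exact transfer matrices}

\subsection{Reduction to a first order system}
By a \emph{solution} we shall always mean a pair $v=(\varphi,\psi)\in X\times X$ which satisfies \eqref{sys} in the sense of distributions. Its derivative is then in $X\times X$, and $v$ is continuous.

\begin{lemm}\label{reduce}
Let $\varphi$ satisfy \eqref{eig} as a tempered distribution, with $\langle\xi\rangle^{-1}\varphi\in L^2$, and let $\psi=i\tanh D\,\varphi$. Then $v=(\varphi,\psi)$ is a solution, and $\langle\xi\rangle^{-1}v$ is bounded.
\end{lemm}

\begin{proof}
We have $\psi'=-D\tanh D\,\varphi=-\nu M\varphi$ and $\varphi'=D\coth D\,\psi=\psi-\cK\psi'$. By Lemma \ref{weights}, $\langle\xi\rangle^{-1}v$ belongs to $H^1$.
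\end{proof}

The function $\psi$ is the trace on the surface of the stream function which vanishes on the bottom. We take $q=\psi'$ as the unknown, and introduce the operator
\[
 \cV=\cI(\cI-\cK),
\]
which is bounded on $X_\alpha$ for $0<\alpha<\pi$. The solutions with $v(0)=(\varphi_0,\psi_0)$ are exactly the pairs
\begin{equation}\label{recon}
 \varphi=\varphi_0+\psi_0\xi+\cV q,\qquad\psi=\psi_0+\cI q,
\end{equation}
for which $q\in X$ satisfies
\begin{equation}\label{volt}
 (1+\nu M\cV)q=-\nu M(\varphi_0+\psi_0\xi).
\end{equation}

\subsection{The Cauchy problem with estimates}
Because of the term $\cK$, \eqref{volt} is not a Volterra equation. It is nevertheless uniquely solvable for all $\nu\geq0$.

\begin{prop}\label{invert}
If $M$ is admissible and $\nu\geq0$, then $1+\nu M\cV$ is invertible on $X$. The norm of its inverse is at most $C(1+\nu)$, with $C$ depending only on $h_\pm$.
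\end{prop}

\begin{proof}
Let $q\in C_c^\infty(\R)$ be real, and put $u=\cI q$, $p=\cV q$ and $r=q+\nu Mp$. We need the following sign property.

\begin{lemm}\label{sign}
One has $\displaystyle\int_\R\frac{u\,p}{\sinh\pi\xi}\,d\xi\geq0$.
\end{lemm}

\begin{proof}
Consider the bounded harmonic function in $S$ which equals $u$ on $\eta=0$ and $0$ on $\eta=-1$. Since $u$ is smooth and is constant near $\pm\infty$, this function is smooth up to the boundary and has a bounded gradient. Its $\eta$-derivative on $\eta=0$ is $D\coth D\,u=u-\cK q=p'$. It is therefore the imaginary part of a holomorphic function $f$ of at most linear growth, with $f=p+iu$ on $\R$. In particular $f(0)=0$. On $\eta=-1$ the function $f$ is real, and it extends across this line by reflection.

The only singularity of $f(w)^2/\sinh\pi w$ in $\overline S$ is a pole at $w=-i$, with residue $-f(-i)^2/\pi$. Move the line of integration from $\eta=0$ to $\eta=-1$, passing above the pole along a small half circle. The integrand is real on $\eta=-1$, and in the limit the half circle contributes $if(-i)^2$. Taking imaginary parts,
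\[
 2\int_\R\frac{u\,p}{\sinh\pi\xi}\,d\xi=f(-i)^2\geq0 . \qedhere
\]
\end{proof}

Set
\[
 [u]^2=\int_\R u^2\frac{\cosh\pi\xi}{\sinh^2\pi\xi}\,d\xi,
\]
which is finite because $u(0)=0$. For the same reason there is no boundary term at the origin in the following integration by parts:
\[
 \int\frac{u\,q}{M\sinh\pi\xi}\,d\xi
 =\frac12\int u^2\,\frac{\pi M\cosh\pi\xi+M'\sinh\pi\xi}{M^2\sinh^2\pi\xi}\,d\xi
 \geq\frac{\pi h_-}{4h_+^2}[u]^2 .
\]
The inequality comes from \eqref{adm}. Adding $\nu$ times the inequality of Lemma \ref{sign}, we find
\[
 \frac{\pi h_-}{4h_+^2}[u]^2\leq\int\frac{u\,r}{M\sinh\pi\xi}\,d\xi\leq C[u]\,|r|_X ,
\]
and so $[u]\leq C|r|_X$. Now $p=\cI u-\cK u+(\cK u)(0)$. We have $|u|_X\leq[u]$, and $|(\cK u)(0)|\leq C[u]$ by \eqref{kernels} and the Cauchy--Schwarz inequality. Hence $|p|_X\leq C|r|_X$, and
\[
 |q|_X\leq C(1+\nu)\,|(1+\nu M\cV)q|_X .
\]
This estimate extends to all $q\in X$ by density and by taking real and imaginary parts. It holds for every $\nu\geq0$, and the operator is the identity at $\nu=0$. Invertibility follows by the method of continuity.
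\end{proof}

\begin{thm}\label{transfer}
For every $\Lambda>0$ there are $\alpha\in(0,\pi/2)$ and a bounded connected open set $\cN\subset\C$ containing $[0,\Lambda]$, such that the following holds for all admissible $M$ and all $\nu\in\cN$.

{\bf (i)} Given $\xi'\in\R$ and $v'\in\C^2$, there is a unique solution with $v(\xi')=v'$. We write it $v(\xi)=T_M(\xi,\xi')v'$. The matrices $T_M$ are holomorphic in $\nu$, are real for real $\nu$, and satisfy $T_M(\xi,\xi')T_M(\xi',\xi'')=T_M(\xi,\xi'')$ and
\begin{equation}\label{growth}
 \|T_M(\xi,\xi')\|+\|\partial_\xi T_M(\xi,\xi')\|\leq Ce^{\alpha|\xi-\xi'|}.
\end{equation}

{\bf (ii)} Let $N$ also be admissible, and let $v=(\varphi,\psi)$ be a solution for $M$. For $|\xi-\xi'|\leq R$,
\begin{equation}\label{perturb}
 \big|\big(T_M(\xi,\xi')-T_N(\xi,\xi')\big)v(\xi')\big|\leq C_R\,\big|e^{-\pi|\cdot-\xi'|/2}(M-N)\varphi\big|_{L^2}.
\end{equation}
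\end{thm}

\begin{proof}
Translates of admissible functions are admissible, so we may take $\xi'=0$. Combine Proposition \ref{invert}, Lemma \ref{weights}(ii) and a Neumann series. If $\alpha<\pi/2$ is close to $\pi/2$ and $\cN$ is a small neighborhood of $[0,\Lambda]$, then $1+\nu M\cV$ is invertible both on $X$ and on $X_\alpha\subset X$, with bounds uniform in $M$ and $\nu$. Thus \eqref{volt} has a unique solution in $X$. It is holomorphic in $\nu$, and $|q|_\alpha\leq C|v'|$.

By \eqref{recon}, by \eqref{sys}, and by the derivative of \eqref{sys}, in which $M'$ is bounded, the same bound holds for $v$ and its first two derivatives. The Sobolev inequality gives \eqref{growth}. The composition law follows from uniqueness.

For (ii), let $\tilde q$ solve \eqref{volt} with $N$ in place of $M$ and the same data. Subtraction gives
\[
 (1+\nu N\cV)(\tilde q-q)=\nu(M-N)\varphi .
\]
Hence $|\tilde q-q|_X\leq C|(M-N)\varphi|_X$, and \eqref{recon} yields \eqref{perturb}.
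\end{proof}

For $\nu\geq0$ the matrices $T_M$ do not depend on the choice of $\Lambda$. We define
\[
 A_n(\omega,\nu)=T_{M_\omega}(\xi_n,0)\quad(n\in\Z),\qquad A=A_1,
\]
and we often omit $\nu$. By \eqref{cov}, $A_{n+j}(\omega)=A_n(\sigma^j\omega)A_j(\omega)$. The matrices $A^{\pm1}$ are bounded, because $\xi_1\leq\ell_+/h_-$. Each $A_n$ is continuous in $(\omega,\nu)$, by Proposition \ref{conf}, \eqref{growth}, \eqref{perturb} and dominated convergence.

\subsection{Bottoms which agree on a half-line}
We write $\omega^+=(\omega_n)_{n\geq0}$ and $\omega^-=(\omega_n)_{n<0}$.

\begin{prop}\label{holo}
If $\tom^\pm=\omega^\pm$, the limit
\[
 H^\pm(\tom,\omega)=\lim_{n\to\pm\infty}A_n(\tom)^{-1}A_n(\omega)
\]
exists, uniformly in the pair $(\tom,\omega)$ and in $\nu\in\cN$. It is uniformly bounded, continuous, and holomorphic in $\nu$. At $\nu=0$ it is upper triangular with unit diagonal.
\end{prop}

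\begin{proof}
Consider the sign $+$. Let $M=M_\omega$ and $N=M_{\tom}(\cdot+s)$, with $s$ as in Proposition \ref{memory}. That proposition says that
\begin{equation}\label{balance}
 e^{\pi\xi/2}|M(\xi)-N(\xi)|\leq Ce^{-\pi|\xi|/2}.
\end{equation}
Let $v=(\varphi,\psi)$ be a solution for $M$ with $|v(0)|=1$, so that $|\varphi|_X\leq C$. For $0\leq t\leq t'\leq t+1$,
\[
 T_N(0,t')v(t')-T_N(0,t)v(t)=T_N(0,t')\big(T_M(t',t)-T_N(t',t)\big)v(t).
\]
We apply \eqref{growth}, \eqref{perturb}, the inequality $|\xi-t|\geq t-\xi$, and \eqref{balance}. The norm of this vector is at most
\[
 Ce^{\alpha t}e^{-\pi t/2}\,\big|e^{\pi\xi/2}(M-N)\varphi\big|_{L^2}\leq Ce^{-(\pi/2-\alpha)t}.
\]
Therefore $T_N(0,t)T_M(t,0)$ converges uniformly, as $t\to\infty$, to a bounded limit. Next,
\[
 A_n(\tom)^{-1}A_n(\omega)=T_N(-s,0)\,T_N(0,\xi_n)\,T_N(\xi_n,\tilde\xi_n-s)\,T_M(\xi_n,0).
\]
The third factor on the right differs from the identity by $O(e^{-\pi\xi_n})$, by Proposition \ref{memory} and \eqref{growth}. Omitting it produces an error $O(e^{(2\alpha-\pi)\xi_n})$. This tends to zero uniformly, since $\xi_n\geq n\ell_-/h_+$. The convergence is proved, and continuity and analyticity follow from it. At $\nu=0$ one has $A_n=\left(\begin{smallmatrix}1&\xi_n\\0&1\end{smallmatrix}\right)$, which gives the last assertion.

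The sign $-$ is reduced to the sign $+$ by reflecting the bottom. Indeed, $(\varphi(-\xi),-\psi(-\xi))$ is a solution for $M(-\xi)$.
\end{proof}

The definition shows that, whenever both sides are defined,
\begin{equation}\label{hid}
\begin{aligned}
 H^\pm(\omega'',\omega')H^\pm(\omega',\omega)&=H^\pm(\omega'',\omega),\\
 H^\pm(\sigma^n\tom,\sigma^n\omega)A_n(\omega)&=A_n(\tom)H^\pm(\tom,\omega).
\end{aligned}
\end{equation}
In particular the inverse of $H^\pm(\tom,\omega)$ is $H^\pm(\omega,\tom)$, which is also bounded.

\subsection{The homogenization limit and the exceptional frequencies}
Two properties of the transfer matrices can be read off in the limit $\nu\to0$, and then extended by analyticity.

\begin{prop}\label{det}
If $\omega$ has period $n$, then $\det A_n(\omega)=1$. For arbitrary $\omega$ and $n$, and for $\nu\in\cN$, one has $C^{-1}\leq|\det A_n(\omega)|\leq C$.
\end{prop}

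\begin{proof}
In the periodic case $M$ has period $L=\xi_n$. For $0<\theta<\pi$, problem \eqref{eig} with the condition $\varphi(\xi+L)=e^{i\theta}\varphi(\xi)$ is self-adjoint with compact resolvent. Its lowest eigenvalue $\nu(\theta)$ is positive, and the test function $e^{i\theta\xi/L}$ shows that $\nu(\theta)\leq\theta^2/(L^2h_-)$. By Lemma \ref{reduce}, the real matrix $A_n(\omega,\nu(\theta))$ has the nonreal eigenvalue $e^{i\theta}$, so its determinant is $1$. The points $\nu(\theta)$ accumulate at $0\in\cN$, and hence $\det A_n=1$ throughout $\cN$.

For general $\omega$ it is enough to treat $n\geq1$. Let $\omega'$ be the sequence of period $n$ which agrees with $\omega$ at the indices $0,\dots,n-1$. Let $\omega''$ agree with $\omega'$ at indices below $n$, and with $\omega$ at nonnegative indices. By \eqref{hid}, $A_n(\omega'')$ is obtained from $A_n(\omega)$, and also from $A_n(\omega')$, by multiplying on each side by a matrix $H^\pm$. These factors and their inverses are bounded.
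\end{proof}

\begin{rema}
Over a periodic bottom, every Bloch wave thus satisfies $2\cos\theta=\operatorname{tr}A_n(\nu)$. So $\nu$ determines $\theta\in[0,\pi]$, and all band functions are strictly monotone on this interval, as for Hill's equation. For the band structure over bottoms of small amplitude see \cite{CGLS}.
\end{rema}

Let $\omega^a,\omega^b$ be the sequences in \eqref{hyp}, with periods $n_a,n_b$. Let $\omega^c$ agree with $\omega^a$ at negative indices and with $\omega^b$ at the others. Put
\[
 H=H^+(\omega^b,\omega^c)H^-(\omega^c,\omega^a),\qquad
 P_a=A_{n_a}(\omega^a),\qquad P_b=H^{-1}A_{n_b}(\omega^b)H,
\]
and define the exceptional set by
\[
 \cE=\{\nu\geq0:\delta(\nu)=0\},\qquad\delta(\nu)=\det\big(P_a^2P_b^2-P_b^2P_a^2\big).
\]

\begin{prop}\label{discrete}
The set $\cE$ contains $0$, and its intersection with any bounded interval is finite. If $\nu\in[0,\infty)\setminus\cE$, no probability measure on the projective line $\RP$ is invariant under both $P_a$ and $P_b$.
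\end{prop}

\begin{proof}
For $j=a,b$, let $\ell^j$ and $L^j$ be the periods of the corresponding bottom in $x$ and in $\xi$. At $\nu=0$ the solutions are $(\varphi_0+\psi_0\xi,\psi_0)$. Using the second equation of \eqref{sys} and $\int_0^{L^j}M=\ell^j$, we get
\[
 A_{n_j}(\omega^j)=\begin{pmatrix}1+O(\nu)&L^j+O(\nu)\\-\nu\ell^j+O(\nu^2)&1+O(\nu)\end{pmatrix}.
\]
Pass to the coordinates $(\varphi,\psi/\sqrt\nu)$, which does not change $\delta$. In these coordinates $H=1+O(\sqrt\nu)$, by the last assertion of Proposition \ref{holo}, and therefore
\[
 P_j=1+\sqrt\nu\,Y_j+O(\nu),\qquad Y_j=\begin{pmatrix}0&L^j\\-\ell^j&0\end{pmatrix}.
\]
It follows that $P_a^2P_b^2-P_b^2P_a^2=4\nu(Y_aY_b-Y_bY_a)+O(\nu^{3/2})$. By Proposition \ref{cell},
\[
 \delta(\nu)=-16\,\nu^2(L^aL^b)^2\big(\heff(\omega^a)-\heff(\omega^b)\big)^2+O(\nu^{5/2}).
\]
So $\delta$ vanishes at $0$ but not identically. Being holomorphic in $\cN$, it has finitely many zeros in $[0,\Lambda]$, for every $\Lambda$.

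Suppose that $P_a,P_b\in SL(2,\R)$ preserve a probability measure on $\RP$. If the group that they generate is bounded, it is conjugate to a group of rotations. Then $P_a$ and $P_b$ commute, and $\delta=0$. If the group is unbounded, a sequence of its elements, after normalization, converges to a matrix of rank one. The measure is then carried by the range and the kernel of that matrix (this is Furstenberg's lemma \cite{Fu}). In that case $P_a^2$ and $P_b^2$ have a common eigenvector, and again $\delta=0$.
\end{proof}

\section{Localization with estimates}

We now use the independence of the cells. For $\nu\geq0$ let
\[
 \gamma(\nu)=\lim_{n\to\infty}\frac1n\EE\log\|A_n(\cdot,\nu)\| .
\]
By Proposition \ref{det}, the two Lyapunov exponents of $A$ are $\pm\gamma(\nu)$.

Fix a cell $o\in\cA$. Let $\pi^\pm\omega$ be the sequence obtained by keeping $\omega^\pm$ and replacing all other cells by $o$. Define
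\[
 W^\pm(\omega)=H^\pm(\pi^\pm\omega,\omega),\qquad
 A_n^\pm(\omega)=W^\pm(\sigma^n\omega)A_n(\omega)W^\pm(\omega)^{-1}.
\]
The matrices $W^\pm$ and their inverses are bounded, continuous, and holomorphic in $\nu$. By \eqref{hid}, $A_1^+(\omega)$ depends only on the cells $\omega_j$ with $j\geq0$, and $A_1^-(\omega)$ only on those with $j\leq0$. We abbreviate $B_n=A_n^-$. For $n\geq1$ this matrix depends only on the cells with $j<n$.

\subsection{Positivity of the Lyapunov exponent}
An \emph{invariant family} for $A$ is a measurable family $m_\omega$ of probability measures on $\RP$ such that $A(\omega)m_\omega=m_{\sigma\omega}$ almost surely. At least one exists, by the Krylov--Bogolyubov argument. We shall use the following form of Ledrappier's theorem \cite{Le}; see also \cite[Theorem B]{AV}.

\smallskip
\emph{Consider a bounded measurable $GL(2,\R)$-valued cocycle, with bounded inverse, over a two-sided Bernoulli shift. Suppose that it depends only on $\omega^+$ and that its two Lyapunov exponents are equal. Then each of its invariant families agrees almost surely with a function of $\omega^+$.}
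\smallskip

\begin{lemm}\label{rigid}
Let $\nu\geq0$. Suppose that $A$ has an invariant family such that, almost surely, $W^+(\omega)m_\omega=m^+(\omega^+)$ and $W^-(\omega)m_\omega=m^-(\omega^-)$ for some measurable functions $m^\pm$. Then $\nu\in\cE$.
\end{lemm}

\begin{proof}
Almost surely,
\begin{equation}\label{match}
 m^-(\omega^-)=W^-(\omega)W^+(\omega)^{-1}m^+(\omega^+).
\end{equation}
The variables $\omega^+$ and $\omega^-$ are independent. Fixing a typical $\omega^+$, we see that $m^-$ agrees almost everywhere with a weakly continuous function. The same is true of $m^+$. Choose these continuous versions. Since $\PP$ has full support, \eqref{match} then holds for every $\omega$, and the family $m_\omega=W^\pm(\omega)^{-1}m^\pm(\omega^\pm)$ is invariant at every $\omega$.

By \eqref{hid}, $H^\pm(\tom,\omega)m_\omega=m_{\tom}$ whenever $\tom^\pm=\omega^\pm$. Thus $Hm_{\omega^a}=m_{\omega^b}$, and $m_{\omega^a}$ is invariant under $P_a$ and $P_b$. Proposition \ref{discrete} gives $\nu\in\cE$.
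\end{proof}

\begin{thm}\label{positive}
If $\nu\in[0,\infty)\setminus\cE$, then $\gamma(\nu)>0$ and
\begin{equation}\label{unif}
 \liminf_{n\to\infty}\ \inf_{\omega^-,\,e}\ \frac1n\,\EE\big[\log|B_ne|\ \big|\ \omega^-\big]\geq\gamma(\nu),
\end{equation}
where $e$ runs over the unit vectors of $\R^2$, and the conditional expectation is the integral in $\omega^+$.
\end{thm}

\begin{proof}
Suppose that $\gamma(\nu)=0$, and let $m$ be an invariant family for $A$. Ledrappier's theorem applied to $A_1^+$ shows that $W^+m$ depends only on $\omega^+$. The cocycle $A_{-1}^-$ over $\sigma^{-1}$ depends only on $\omega^-$, and the same theorem shows that $W^-m$ depends only on $\omega^-$. This contradicts Lemma \ref{rigid}. Hence $\gamma=\gamma(\nu)>0$.

Consider the Markov chain on the compact space of pairs $(\omega^-,\R e)$ which draws a cell $\omega_0$ according to $\mu$, appends it to $\omega^-$, and replaces $\R e$ by $\R B_1(\omega)e$. It has the Feller property. The average in \eqref{unif} is the expected time average, along this chain, of the continuous function $\int\log|B_1(\omega)e|\,d\mu(\omega_0)$. If \eqref{unif} fails, a weak limit of occupation measures is a stationary measure for which this function has mean less than $\gamma$.

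The marginal of this stationary measure in $\omega^-$ is the product measure. Its conditional measures $m^-(\omega^-)$ form an invariant family for $B_1$. Let $E^u(\omega)$ and $E^s(\omega)$ be the Oseledets lines of $B_1$, with exponents $\gamma$ and $-\gamma$. Every other line approaches $E^u$ under iteration, so by recurrence
\[
 m^-(\omega^-)=(1-t)\,\delta_{E^u(\omega)}+t\,\delta_{E^s(\omega)} .
\]
Here $t$ is constant by ergodicity. The mean in question is $(1-2t)\gamma$, so $t>0$.

The line $E^u$ is determined by the matrices $B_{-n}$, $n\geq1$, and so depends only on $\omega^-$. Since $t>0$, the same is true of $E^s$. On the other hand $W^+(W^-)^{-1}E^s$ is the stable line of $A_1^+$, which depends only on $\omega^+$. The Dirac masses at $(W^-)^{-1}E^s$ therefore satisfy the assumptions of Lemma \ref{rigid}, which is again a contradiction.
\end{proof}

\subsection{Large deviation estimates}
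In this subsection and the next we fix $\nu_0\in(0,\infty)\setminus\cE$ and $\Lambda>\nu_0$, and we write $\gamma=\gamma(\nu_0)$.

\begin{prop}\label{ldt}
For every $\varepsilon>0$ there are $r,c>0$ and $n_0$ such that, for $n\geq n_0$,
\begin{equation}\label{upper}
 \PP\Big(\sup_{\nu\in\C,\ |\nu-\nu_0|\leq2r}\|B_n(\omega,\nu)\|>e^{(\gamma+\varepsilon)n}\Big)\leq e^{-cn},
\end{equation}
and, for every $\omega^-$ and every $\nu\in[\nu_0-r,\nu_0+r]$,
\begin{equation}\label{lower}
 \PP\big(\|B_n(\omega,\nu)\|<e^{(\gamma-\varepsilon)n}\ \big|\ \omega^-\big)\leq e^{-cn}.
\end{equation}
In particular $|\gamma(\nu)-\gamma|\leq\varepsilon$ on this interval.
\end{prop}

\begin{proof}
By \eqref{hid}, a change of $\omega^-$ changes $\log\|B_k\|$ by an amount which is bounded independently of $k\geq1$. Together with \eqref{unif}, this lets us fix $k$ so large that at $\nu=\nu_0$, for all $\omega^-$ and all unit vectors $e$,
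\[
 (\gamma-\tfrac\varepsilon4)k\leq\EE\big[\log|B_ke|\,\big|\,\omega^-\big]
 \leq\EE\big[\log\|B_k\|\,\big|\,\omega^-\big]\leq(\gamma+\tfrac\varepsilon4)k .
\]
Let $Z=\sup_{|\nu-\nu_0|\leq2r}\log\|B_k\|$. For $r$ small, uniform continuity gives
\[
 \EE[Z\,|\,\omega^-]\leq(\gamma+\tfrac\varepsilon2)k,\qquad
 \EE\big[\log|B_k(\omega,\nu)e|\,\big|\,\omega^-\big]\geq(\gamma-\tfrac\varepsilon2)k
\]
for all real $\nu$ with $|\nu-\nu_0|\leq r$. With $e_j=B_{jk}e/|B_{jk}e|$, we have
\[
 \sup_\nu\log\|B_{lk}\|\leq\sum_{j=0}^{l-1}Z(\sigma^{jk}\omega),\qquad
 \log\|B_{lk}\|\geq\sum_{j=0}^{l-1}\log|B_k(\sigma^{jk}\omega)e_j| .
\]
In both sums the $j$th term is bounded and depends only on the cells of index less than $(j+1)k$. The vector $e_j$ depends only on the cells of index less than $jk$. Conditionally on these cells, the mean of the $j$th term therefore satisfies the bounds above. Azuma's inequality proves both estimates when $n=lk$, with $3\varepsilon/4$ in place of $\varepsilon$. Other values of $n$ only involve additional bounded factors.
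\end{proof}

\subsection{Double resonances}
For a solution $v$ we write $v_j=v(\xi_j)$. Fix $0<\kappa<\gamma/10$. We call $\nu$ \emph{nonresonant} at the site $m$ and the scale $n$ if every real solution satisfies
\begin{equation}\label{nonres}
 |v_m|\leq e^{-(\gamma-6\kappa)n}\max\big(|v_{m-n}|,|v_{m+n}|\big).
\end{equation}

\begin{prop}\label{double}
There are an interval $J=[\nu_0-r,\nu_0+r]$ with $r>0$, and constants $c>0$ and $n_0$, with the following property. If $n\geq n_0$ and $|m-m'|\geq2n$, then with probability at least $1-e^{-cn}$ every $\nu\in J$ is nonresonant at scale $n$ at one of the two sites $m$, $m'$.
\end{prop}

\begin{proof}
We may assume that $m<m'$. Let $r_0$ and $c_0$ be given by Proposition \ref{ldt} for $\varepsilon=\kappa$. Apply that proposition again with $\varepsilon=\min(\kappa,c_0/5)$, and let $r\leq r_0$ be the resulting radius. For $j=m,m'$ set
\[
 R_j(\nu)=Q_jP_j,\qquad P_j=B_n(\sigma^{j-n}\omega,\nu),\qquad Q_j=B_n(\sigma^j\omega,\nu).
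\]
Below we discard a fixed number of events, each of probability exponentially small in $n$. First, by \eqref{upper}, we may assume that
\begin{equation}\label{halves}
 \|P_j\|,\ \|Q_j\|\leq e^{(\gamma+\varepsilon)n}\qquad(j=m,m',\quad|\nu-\nu_0|\leq2r).
\end{equation}

\smallskip\noindent
- \emph{A criterion for nonresonance.} For a real unit vector $e$ and real invertible matrices $P,Q$,
\[
 QP=(Qe)(P^Te)^T+(Qe^\perp)(P^Te^\perp)^T,\qquad|P^Te^\perp|=|\det P|\,|P^{-1}e| .
\]
Take $e$ parallel to $W^-(\sigma^j\omega)v_j$. Proposition \ref{det} and \eqref{halves} give
\[
 |v_j|\,\|R_j(\nu)\|\leq Ce^{(\gamma+\kappa)n}\max\big(|v_{j-n}|,|v_{j+n}|\big).
\]
For large $n$, therefore, $\nu\in J$ is nonresonant at $j$ as soon as
\begin{equation}\label{crit}
 \|R_j(\nu)\|>e^{2(\gamma-2\kappa)n}.
\end{equation}

\smallskip\noindent
- \emph{The site $m$.} The function
\[
 g(\nu)=\operatorname{tr}\big(R_m(\nu)^TR_m(\nu)\big)-e^{4(\gamma-2\kappa)n}
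\]
is holomorphic and bounded by $e^{Cn}$ for $|\nu-\nu_0|\leq2r$. In $J$, condition \eqref{crit} for $j=m$ fails exactly on the set $\cB=\{\nu\in J:g(\nu)\leq0\}$. By \eqref{lower} and Fubini's theorem, $\EE|\cB|\leq2re^{-2c_0n}$. Using Markov's inequality, and \eqref{lower} at $\nu_0$, we may assume that
\[
 |\cB|\leq e^{-c_0n},\qquad g(\nu_0)\geq1 .
\]
By Jensen's formula, $g$ then has at most $Cn$ zeros in $J$. Every $\nu\in\cB$ lies within $e^{-c_0n}$ of one of them, namely the first zero met in going from $\nu$ towards $\nu_0$.

\smallskip\noindent
- \emph{The site $m'$.} The function $g$ depends only on the cells of index less than $m+n$, and $m+n\leq m'-n$. Condition on the cells of index less than $m'-n$. The zeros of $g$ are then fixed, and \eqref{lower} applies to $R_{m'}$ at each of them. Since there are at most $Cn$ zeros, we may assume that $\|R_{m'}\|\geq e^{2(\gamma-\varepsilon)n}$ at all zeros in $J$. By \eqref{halves} and Cauchy's estimate, $\|\partial_\nu R_{m'}\|\leq r^{-1}e^{2(\gamma+\varepsilon)n}$ on $J$. Hence, for $\nu\in\cB$,
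\[
 \|R_{m'}(\nu)\|\geq e^{2(\gamma-\varepsilon)n}\big(1-r^{-1}e^{(4\varepsilon-c_0)n}\big).
\]
As $5\varepsilon\leq c_0$ and $\varepsilon\leq\kappa$, this implies \eqref{crit} for $j=m'$ when $n$ is large.
\end{proof}

\subsection{Spectral and dynamical localization}

\begin{thm}\label{main}
Assume \eqref{hyp}. The set $\cE$ has no finite point of accumulation, and $\gamma$ is positive and continuous on $[0,\infty)\setminus\cE$.

{\bf (i)} Almost surely, $G_\omega$ has pure point spectrum, and its eigenvalues are simple and lie outside $\cE$. Every eigenfunction $\varphi$, with eigenvalue $\nu$ and flux $\psi$, satisfies
\begin{equation}\label{rate}
 \lim_{|x|\to\infty}\frac1{|x|}\log\big(|\varphi(x)|+|\psi(x)|\big)=-\frac{\gamma(\nu)}{\EE\,\ell_0}.
\end{equation}

{\bf (ii)} For every compact interval $I\subset[0,\infty)\setminus\cE$ there are $C,c>0$ such that, for all $m,m'\in\Z$,
\[
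 \EE\,\sup_{t\in\R}\big\|\chi_m\,e^{it\sqrt{G_\omega}}\,1_I(G_\omega)\,\chi_{m'}\big\|_{L^2\to L^2}\leq Ce^{-c|m-m'|}.
\]
\end{thm}

\begin{proof}
The first sentence follows from Proposition \ref{discrete}, Theorem \ref{positive} and Proposition \ref{ldt}. We write $G=G_\omega$. On the range of $1_{[0,\Lambda]}(G)$, the $H^1$ norms of $\varphi$ and of $\psi=i\tanh D\,\varphi$ are bounded by $C|\varphi|_{L^2}$. Evaluation of $v=(\varphi,\psi)$ at a point is thus a bounded linear map on this range. By Bessel's inequality, every orthonormal family $(\varphi^i)$ in it satisfies
\begin{equation}\label{bessel}
 \sum_i|v^i(\xi)|^2\leq C\qquad(\xi\in\R).
\end{equation}

\smallskip\noindent
- \emph{Generalized eigenfunctions.} We recall the classical argument of Shnol and Berezanskii. Let $u$ be in the range of $1_{[0,\Lambda]}(G)$, with spectral measure $\mu_u$. By \eqref{bessel}, $\langle\xi\rangle^{-1}1_{[0,\Lambda]}(G)$ is a Hilbert--Schmidt operator. For Borel sets $E\subset[0,\Lambda]$,
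\[
 |\langle\xi\rangle^{-1}1_E(G)u|_{L^2(Md\xi)}\leq\|\langle\xi\rangle^{-1}1_E(G)\|_{HS}\ \mu_u(E)^{1/2},
\]
and the squares of both factors on the right are finite measures. The Hilbert space valued measure $E\mapsto\langle\xi\rangle^{-1}1_E(G)u$ therefore has bounded variation, and it is absolutely continuous with respect to $\mu_u$. The Radon--Nikodym theorem gives
\[
 1_E(G)u=\int_E\varphi_\nu\,d\mu_u(\nu),\qquad\langle\xi\rangle^{-1}\varphi_\nu\in L^2 .
\]
Taking for $E$ the set where $\varphi_\nu=0$, we see that this set is $\mu_u$-null. Also $G1_E(G)u=\int_E\nu\varphi_\nu\,d\mu_u$. Testing against a countable dense set of Schwartz functions shows that $\varphi_\nu$ satisfies \eqref{eig} for $\mu_u$-almost every $\nu$. By Lemma \ref{reduce}, for these $\nu$ there is a nonzero solution with $|v_j|=O(1+|j|)$, which we may take to be real.

\smallskip\noindent
- \emph{Exponential decay.} Fix $\nu_0$, $\kappa$ and $J$ as in Proposition \ref{double}, and put $\gamma=\gamma(\nu_0)$. By the Borel--Cantelli lemma, almost surely the following holds for all large $n$: if $2n\leq|m|\leq n^2$, every $\nu\in J$ is nonresonant at scale $n$ either at $0$ or at $m$.

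Let $\nu\in J$ have a nonzero real solution with $|v_j|=O(1+|j|)$. By Theorem \ref{transfer}, $v_0\neq0$, so \eqref{nonres} fails at the site $0$ for all large $n$. It then holds at every site with $2n\leq|m|\leq n^2$. Given a large $|m|$, take $n=\lceil\sqrt{2|m|}\,\rceil$ and iterate \eqref{nonres} $\lfloor|m|/n\rfloor-2$ times, starting from $m$. All the sites $j$ that occur satisfy $2n\leq|j|\leq2|m|$. We obtain
\[
 |v_m|=O\big(|m|\,e^{-(\gamma-6\kappa)(|m|-3n)}\big).
\]
In the other direction, $|v_0|\leq C\|A_m\||v_m|$ by Proposition \ref{det}. By \eqref{upper} and the Borel--Cantelli lemma, almost surely $\sup_J\|A_m\|\leq Ce^{(\gamma+\kappa)|m|}$ for large $|m|$. For negative $m$ we use here that $A_m(\omega)=A_{|m|}(\sigma^m\omega)^{-1}$. Since $|\gamma(\nu)-\gamma|\leq\kappa$, all limit points of $|m|^{-1}\log|v_m|$ lie within $7\kappa$ of $-\gamma(\nu)$.

For each integer $l\geq1$, cover $(0,\infty)\setminus\cE$ by countably many such intervals, with $\kappa\leq1/l$. We conclude that almost surely, for all $\nu\notin\cE$ at once, every nonzero real solution of at most linear growth satisfies
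\begin{equation}\label{ratecell}
 \lim_{|m|\to\infty}\frac1{|m|}\log|v_m|=-\gamma(\nu).
\end{equation}
By \eqref{growth}, $|v(\xi)|$ is comparable to $|v_m|$ on $[\xi_m,\xi_{m+1}]$. Also $x_m/m\to\EE\,\ell_0$ almost surely. Thus \eqref{ratecell} implies \eqref{rate}.

\smallskip\noindent
- \emph{Proof of} (i). By the two previous steps, for almost every $\omega$ and for every $u$ as above, $\mu_u$-almost every $\nu\notin\cE$ is an eigenvalue. So $\mu_u$ is carried by a countable set. As $\Lambda$ is arbitrary, the spectrum is pure point.

An eigenfunction has $v\in H^1$, and hence $\sum_j|v_j|^2<\infty$. Two independent solutions with this property would force $\det A_j\to0$, contrary to Proposition \ref{det}. The eigenvalues are therefore simple.

Finally, fix $\nu\in\cE$. If there is a nonzero square summable solution, put $p_j(\omega)=|v_j|^2/\sum_i|v_i|^2$, and otherwise put $p_j(\omega)=0$. Then $p_j=p_0\circ\sigma^j$ and $\sum_jp_j\leq1$, so $\EE\,p_j=0$ for every $j$. Thus $\nu$ is almost surely not an eigenvalue. Since $\cE$ is countable, (i) is proved.

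\smallskip\noindent
- \emph{Proof of} (ii). Let $\varphi^i$ be the real normalized eigenfunctions, with eigenvalues $\nu_i$. By (i) and \eqref{growth}, the supremum in (ii) is at most
\[
 C\sum_{\nu_i\in I}|v^i_m|\,|v^i_{m'}| .
\]
By compactness it suffices to bound the expectation of this sum with $I$ replaced by an interval $J$ from Proposition \ref{double}. The sum is always at most $C$, by \eqref{bessel} and the Cauchy--Schwarz inequality. We may therefore assume that $n=\lfloor|m-m'|/2\rfloor\geq n_0$. Outside an event of probability $e^{-cn}$, each term is at most
\[
 e^{-(\gamma-6\kappa)n}\sum_\pm\big(|v^i_{m\pm n}|\,|v^i_{m'}|+|v^i_m|\,|v^i_{m'\pm n}|\big).
\]
Summing over $i$ with the help of \eqref{bessel}, we find that the expectation is at most $Ce^{-(\gamma-6\kappa)n}+Ce^{-cn}$. This proves (ii).
\end{proof}

\end{document}
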